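\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\bM}{\mathbf M}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\med}{median}
\DeclareMathOperator*{\osc}{osc}

\title[The H\"older exponent in Nirenberg's theorem]{Sharp H\"older regularity for \\ fully nonlinear elliptic PDEs in the plane}
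\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of the H\"older exponent in Nirenberg's theorem for the planar equation $F(D^2u)=0$. If $K$ is the ellipticity ratio, then solutions belong to $C^{2,c/\sqrt K}$ with an absolute constant $c$. The exponents known so far were of order $1/K$, and the square root cannot be improved. For Isaacs equations with finitely many operators we find the optimal exponent for every $K$. It equals $\arctan\sqrt{3K}/\arctan\sqrt{K/3}-1$. The results apply equally to autonomous Beltrami equations with a real-valued structure field.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two closely related equations in a planar domain, the fully nonlinear equation
\begin{equation}\label{FN}
F(D^2u)=0
\end{equation}
and the autonomous Beltrami equation
\begin{equation}\label{Bel}
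f_{\bar z}=\cH(f_z).
\end{equation}
The operator $F$ is defined on symmetric $2\times2$ matrices and is uniformly elliptic with ratio $K>1$. After multiplying $F$ by a constant, this means that
\begin{equation}\label{ell}
\tr N\le F(M+N)-F(M)\le K\tr N\qquad\text{whenever } N\ge0.
\end{equation}
No convexity or smoothness is assumed. By Nirenberg's theorem of 1953 \cite{Nirenberg}, solutions of \eqref{FN} lie in $C^{2,\alpha}_{\loc}$ for some $\alpha=\alpha(K)>0$. In particular viscosity solutions are classical, see \cite[Chapter 4]{FRRO}, and we simply call them solutions. We ask how large $\alpha$ can be taken.

\smallskip

If $u$ solves \eqref{FN}, then $f=u_x-iu_y$ solves \eqref{Bel} with a real-valued field $\cH$ whose Lipschitz constant is at most
\[
k=\frac{K-1}{K+1}.
\]
The derivatives of $f$ are then $K$-quasiregular, and Morrey's theorem \cite{Morrey} gives $\alpha=1/K$. This has been improved in two ways. First, each derivative of $u$ solves a linear equation in non-divergence form, and Baernstein and Kovalev \cite{BK} went beyond $1/K$ for such equations. See \cite{HouZhu} for a refinement and \cite{Goffi} for the application to \eqref{FN}. Second, Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK} improved the exponent for \eqref{Bel} with an arbitrary $k$-Lipschitz field. They conjectured the value $3/(2K+1)$, and this was recently proved by Huang and Zhu \cite{HZ}.

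All these exponents are of order $1/K$, and neither route can give more. Indeed, $3/(2K+1)$ is optimal for complex-valued $\cH$ \cite{ACFJK}, while $r^{1+a}\cos2\theta$ solves a linear equation of ratio $K$ for some $0<a<3/K$. Our first main result shows that for \eqref{FN} the true order is different. We write $\D_r=\D(0,r)$.

\begin{thm}\label{main}
There are absolute constants $c,C>0$ such that, under \eqref{ell}, every solution of \eqref{FN} belongs to $C^{2,\alpha}_{\loc}$ with
\[
\alpha=\frac{c}{\sqrt K}.
\]
For solutions in the unit disc,
\begin{equation}\label{mainest}
[D^2u]_{C^\alpha(\D_{1/2})}\le CK\,\|D^2u\|_{L^2(\D_1)}.
\end{equation}
On the other hand, for every $K$ there are an operator satisfying \eqref{ell} and a solution that does not belong to $C^{2,3/\sqrt K}_{\loc}$.
\end{thm}

In the language of \cite{ACFJK} this reads as follows.

\begin{cor}\label{corBel}
If $\cH:\C\to\R$ is $k$-Lipschitz, then every $W^{1,2}_{\loc}$-solution of \eqref{Bel} belongs to $C^{1,c/\sqrt K}_{\loc}$.
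\end{cor}

The basic examples of non-convex operators are the Isaacs operators
\begin{equation}\label{Isaacs}
F(M)=\max_{1\le i\le m}\ \min_{1\le j\le m}\bigl(\tr(A_{ij}M)-g_{ij}\bigr),\qquad I\le A_{ij}\le KI.
\end{equation}
When only two linear operators occur, Caffarelli, De Silva and Savin \cite{CDS} proved that planar solutions are $C^{2,1}$. Fern\'andez-Real \cite{FR} has shown that $C^{2,1}$-regularity fails for general Bellman equations, and he points out that the optimal exponent is unknown even for finite families. Our second main result gives the optimal exponent for the class \eqref{Isaacs}. Set
\begin{equation}\label{gamma}
\gamma_K=\frac{\arctan\sqrt{3K}}{\arctan\sqrt{K/3}}-1=\frac{\arctan\sqrt{(1-k^2)/3}}{\arctan\sqrt{K/3}}.
\end{equation}
The second expression shows that $0<\gamma_K<\min\{1,3/\sqrt K\}$ and that
\[
\gamma_K\sim\frac{4}{\pi\sqrt{3K}}\qquad\text{as }K\to\infty.
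\]
For instance $\gamma_{100}\approx0.081$, whereas $3/(2K+1)\approx0.015$ when $K=100$.

\begin{thm}\label{exact}
Let $F$ be given by \eqref{Isaacs}, and let $u$ be a solution of \eqref{FN} in a domain $\Omega$, not a quadratic polynomial. For every $z_0\in\Omega$ there is $\alpha(z_0)\ge\gamma_K$ such that
\[
|D^3u(z)|\simeq|z-z_0|^{\alpha(z_0)-1}\qquad\text{for a.e. $z$ near $z_0$}.
\]
In particular $u$ is locally $C^{2,1}$ outside a discrete set, and
\[
u\in C^{2,\gamma_K}_{\loc}(\Omega)\cap W^{3,q}_{\loc}(\Omega)\qquad\text{for all } q<\frac{2}{1-\gamma_K}.
\]
Both the H\"older exponent and the range of $q$ are optimal for every $K$.
\end{thm}

The extremal operator is the median of three linear ones, see Proposition \ref{example}. The formula \eqref{gamma} may be compared with the exponent of Piccinini and Spagnolo \cite{PS} for isotropic equations in divergence form, which is also attained by gluing sectors. Up to the endpoint, $\gamma_K$ governs a much larger class of operators.

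\begin{thm}\label{DC}
Suppose that $F$ satisfies \eqref{ell} and is the difference of two convex $\Lambda$-Lipschitz functions. If $0<\beta<\gamma_K$, then solutions of \eqref{FN} in the unit disc satisfy
\[
\osc_{\D_r}D^2u\le C(K,\Lambda,\beta)\,r^\beta\osc_{\D_1}D^2u,\qquad 0<r<1.
\]
In particular they belong to $C^{2,\beta}_{\loc}$.
\end{thm}

These estimates carry over to equations with variable coefficients.

\begin{cor}\label{Schauder}
Suppose that $F(\cdot,z)$ satisfies \eqref{ell} for every $z$, and that
\begin{equation}\label{Holderdata}
|F(M,z)-F(M,z')|\le C|z-z'|^\beta(1+|M|).
\end{equation}
If $0<\beta<c/\sqrt K$, then viscosity solutions of $F(D^2u,z)=0$ belong to $C^{2,\beta}_{\loc}$. If $F$ has the form \eqref{Isaacs} with $A_{ij},g_{ij}\in C^\beta$, the same holds for all $0<\beta<\gamma_K$.
\end{cor}

The proof of Theorem \ref{main} uses the equation at pairs of distant points, through the inequality $\det(D^2u(z)-D^2u(z'))\le0$. Sign conditions on determinants of increments were used by \v Sver\'ak \cite{Sverak} to prove regularity. Here we combine this one with a convex weight of linear growth, in the spirit of Morawetz estimates \cite{Morawetz}. Truncating the weight at distance $R$ gives a main term of size $R$ and an error of size $K/R$. This is the source of the square root.

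For Theorem \ref{exact} we linearize by a hodograph transformation and expand in eigenfunctions, as Iwaniec and Manfredi \cite{IM} did for $p$-harmonic functions. The eigenvalues are then bounded by solving a planar control problem.

\smallskip

One question remains open. We expect that $\gamma_K$ is the optimal exponent for \emph{every} operator satisfying \eqref{ell}, but in this generality we determine it only up to an absolute factor. Although differences of convex functions are dense among elliptic operators, the constant in Theorem \ref{DC} depends on $\Lambda$, so one cannot pass to the limit. See also Remark \ref{directional}.

\section{Connection to Beltrami equations}

We identify $\R^2$ with $\C$ and write symmetric matrices as
\[
\bM(w,h)=\begin{pmatrix}h+\Re w&-\Im w\\-\Im w&h-\Re w\end{pmatrix},\qquad w\in\C,\ h\in\R.
\]
This matrix acts by $\xi\mapsto h\xi+\bar w\bar\xi$. Its eigenvalues are $h\pm|w|$, so that
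\begin{equation}\label{detnorm}
-\det\bM(w,h)=|w|^2-h^2,\qquad|\bM(w,h)|^2=2(|w|^2+h^2).
\end{equation}
If $f=u_x-iu_y$, then $D^2u=\bM(f_z,f_{\bar z})$. The following correspondence is standard.

\begin{prop}\label{equiv}
If $F$ satisfies \eqref{ell}, there is a $k$-Lipschitz function $\cH:\C\to\R$ such that $F(\bM(w,h))=0$ if and only if $h=\cH(w)$. Thus $f=u_x-iu_y$ solves \eqref{Bel} whenever $u$ solves \eqref{FN}.

Conversely, if $\cH:\C\to\R$ is $k$-Lipschitz, then every $W^{1,2}_{\loc}$-solution of \eqref{Bel} arises locally in this way from an operator satisfying \eqref{ell}.
\end{prop}

\begin{proof}
By \eqref{ell}, the function $h\mapsto F(\bM(w,h))$ has exactly one zero $\cH(w)$. Suppose that $F(M)=F(M')=0$, and split $M-M'=N_+-N_-$ into its positive and negative parts. Then
\[
\tr N_+\le F(M'+N_+)=F(M+N_-)\le K\tr N_-,
\]
and likewise $\tr N_-\le K\tr N_+$. If $M-M'=\bM(w,h)$, these two inequalities say that $|h|\le k|w|$.

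For the converse, put $F(\bM(w,h))=\frac2{1-k}(h-\cH(w))$. A matrix $N=\bM(w,h)\ge0$ has $|w|\le h=\frac12\tr N$, and \eqref{ell} follows. A solution $f$ of \eqref{Bel} is $C^1$ by \cite[Theorem 1]{ACFJK}. Since $f_{\bar z}$ is real, the field $(\Re f,-\Im f)$ is curl free, hence locally the gradient of a solution of \eqref{FN}.
\end{proof}

For a solution $u$ we write $w=f_z$ and $h=f_{\bar z}$. By \cite[Proposition 8 and Lemma 9]{ACFJK}, we have $f\in W^{2,2}_{\loc}$, the map $w$ is $K$-quasiregular, and almost everywhere
\[
|\partial_\nu h|\le k|\partial_\nu w|\qquad\text{for all unit vectors }\nu.
\]
(The normalization $\cH(0)=0$ used there is achieved by subtracting $\cH(0)\bar z$ from $f$.) We measure the size of $D^3u$ by
\[
J=-\det D^2u_x-\det D^2u_y=|\nabla w|^2-|\nabla h|^2,
\]
which does not depend on the choice of orthonormal axes. Since $D^2u_\nu=\bM(\partial_\nu w,\partial_\nu h)$ and $\frac{2(1+k^2)}{1-k^2}=K+\frac1K\le2K$, the identities \eqref{detnorm} give
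\begin{equation}\label{pointwise}
0\le-\det D^2u_\nu\le J\quad\text{and}\quad|D^3u|^2\le2KJ\qquad\text{a.e.}
\end{equation}
Finally, the Lipschitz bound for $\cH$ gives
\begin{equation}\label{chord}
\det\bigl(D^2u(z)-D^2u(z')\bigr)\le0\qquad\text{for all }z,z'.
\end{equation}
The proof of the estimate in Theorem \ref{main} uses only \eqref{pointwise} and \eqref{chord}.

\section{Increments of the Hessian}

In this section $C$ denotes absolute constants. For $v\in W^{2,2}_{\loc}$ and a compactly supported $\psi\in C^{1,1}$, two integrations by parts give the familiar identity
\begin{equation}\label{null}
-\int\psi\det D^2v\,dm=\frac12\int\bigl\langle(\cof D^2\psi)\nabla v,\nabla v\bigr\rangle\,dm.
\end{equation}
The matrix $\cof D^2\psi$ has the same eigenvalues as $D^2\psi$. Hence the integrand on the right is non-negative wherever $\psi$ is convex.

We apply \eqref{null} to the increments of $u_\nu$ in the direction $\nu$. These solve no equation, but on average their Hessian determinants can be bounded from one side.

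\begin{lem}\label{variance}
Let $\psi\ge0$ be a compactly supported $C^{1,1}$-function, and let $u$ be a solution in a neighbourhood of $\operatorname{supp}\psi+\overline{\D_1}$. For a unit vector $\nu$ put
\[
X(z,s,s')=\bigl(D^2u(z+s\nu)-D^2u(z+s'\nu)\bigr)\nu.
\]
Then
\[
\int_0^1\!\!\int_0^1\!\!\int\bigl\langle(\cof D^2\psi)X,X\bigr\rangle\,dm\,ds\,ds'\le4\int_0^1\!\!\int\psi(z)J(z+s\nu)\,dm(z)\,ds.
\]
\end{lem}

\begin{proof}
Let $q=-\det$ and $N_s(z)=D^2u_\nu(z+s\nu)$. Since $q$ is a quadratic form,
\[
\frac12\int_0^1\!\!\int_0^1q(N_s-N_{s'})\,ds\,ds'=\int_0^1q(N_s)\,ds-q\Bigl(\int_0^1N_s\,ds\Bigr).
\]
For almost every $z$ we have $\int_0^1N_s\,ds=D^2u(z+\nu)-D^2u(z)$. By \eqref{chord} and \eqref{pointwise}, the right hand side is therefore at most $\int_0^1J(z+s\nu)\,ds$. Multiply by $\psi$, integrate, and use \eqref{null} with $v=u_\nu(\cdot+s\nu)-u_\nu(\cdot+s'\nu)$, whose gradient is $X$.
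\end{proof}

The vector $X$ contains only one column of the increment of $D^2u$. The rest is recovered from triangles.

\begin{lem}\label{triangle}
Let $\nu_1,\nu_2,\nu_3$ be unit vectors parallel to the sides of an equilateral triangle. If $N_1,N_2,N_3$ are symmetric matrices with sum zero, then
\[
\sum_j|N_j|^2\le C\sum_j|N_j\nu_j|^2.
\]
\end{lem}

\begin{proof}
By rotation we may fix the triangle. Both sides are quadratic forms on a finite dimensional space, so it suffices to show that the right one is definite. If it vanishes, then $N_j=a_j\nu_j^\perp\otimes\nu_j^\perp$. The three matrices $\nu_j^\perp\otimes\nu_j^\perp$ are linearly independent, whence all $a_j=0$.
\end{proof}

We can now prove the key estimate.

\begin{prop}\label{key}
Let $L=60\sqrt K$. There is an absolute constant $C_0$ such that every solution in $\D_L$ satisfies
\[
\int_{\D_1}J\,dm\le C_0\int_{\D_L\setminus\D_1}|z|\,J\,dm.
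\]
\end{prop}

\begin{proof}
Denote the integral on the right by $\cJ$, and write $M=D^2u$ and $R=L/3$.

\medskip
\noindent\emph{Step 1. The weight.} The function $\psi_0(z)=(|z|-2)_+^2/|z|$ is of class $C^{1,1}$ and vanishes in $\D_2$. For $r=|z|>2$ its Hessian has the eigenvalues $8/r^3$ and $(1-4/r^2)/r$. Thus $\psi_0$ is convex, and uniformly convex for $3<|z|<12$. Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\psi=\psi_0\,\chi(|z|/R)$. Then $0\le\psi\le|z|$, and $|D^2\psi|\le C/R$ for $R\le|z|\le2R$.

We use this weight in Lemma \ref{variance}. Since $\psi$ vanishes in $\D_2$, the right hand side there is at most $C\cJ$. On the left, the integrand is non-negative for $|z|<R$. For almost every $z$,
\[
|X(z,s,s')|^2\le\int_0^1|D^3u(z+\tau\nu)|^2\,d\tau.
\]
By \eqref{pointwise}, the contribution of $R\le|z|\le2R$ is thus bounded in absolute value by
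\[
\frac{CK}{R}\int_{R-1<|z|<2R+1}J\,dm\le\frac{CK}{R^2}\,\cJ\le C\cJ.
\]
It follows that for every unit vector $\nu$,
\begin{equation}\label{step1}
\int_0^1\!\!\int_0^1\!\!\int_{3<|z|<12}|X|^2\,dm\,ds\,ds'\le C\cJ.
\end{equation}

\medskip
\noindent\emph{Step 2. Oscillation in an annulus.} In \eqref{step1} keep only $s'\in(0,\frac12)$ and $s=s'+\rho$ with $\rho\in(0,\frac12)$. Replace $z+s'\nu$ by $z$, and integrate over $\nu$. With $\eta=\rho\nu$ we obtain
\[
\int_{|\eta|<1/2}\int_{4<|z|<11}\Bigl|\bigl(M(z+\eta)-M(z)\bigr)\frac{\eta}{|\eta|}\Bigr|^2dm(z)\,dm(\eta)\le C\cJ.
\]
Apply Lemma \ref{triangle} to the increments of $M$ along the sides of the triangle with vertices $z$, $z+\eta$, $z+e^{i\pi/3}\eta$. The map taking $(z,\eta)$ to the initial point and the side vector of any given side preserves measure. Hence
\[
\int_{|\eta|<1/2}\int_{5<|z|<10}|M(z+\eta)-M(z)|^2\,dm(z)\,dm(\eta)\le C\cJ.
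\]
Cover the annulus $A=\{6\le|z|\le7\}$ by a fixed finite family of discs of diameter $1/2$, each meeting $A$. On each disc, $M$ differs from its average by at most $C\sqrt{\cJ}$ in $L^2$. So the averages over intersecting discs differ by at most $C\sqrt{\cJ}$. As $A$ is connected, there is a constant symmetric matrix $M_0$ with
\begin{equation}\label{step2}
\int_A|M-M_0|^2\,dm\le C\cJ.
\end{equation}

\medskip
\noindent\emph{Step 3. Conclusion.} Take a fixed smooth $\psi\ge0$ which equals $1$ in $\D_6$ and is supported in $\D_7$. Use \eqref{null} with $v=u_\nu-\langle M_0\nu,z\rangle$ for the two coordinate directions $\nu$, and add. This gives $\int\psi J\,dm\le C\int_A|M-M_0|^2\,dm$, and the claim follows from \eqref{step2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{corBel}]
Let $u$ be a solution in $\D_1$. Fix $z_0\in\D_{1/2}$ and put $E(r)=\int_{\D(z_0,r)}J\,dm$ for $0<r\le r_0=1/4$. Proposition \ref{key}, applied to $r^{-2}u(z_0+rz)$, gives
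\[
E(r)\le C_0\int_{r<|z-z_0|<Lr}\frac{|z-z_0|}{r}\,J\,dm,\qquad 0<r\le r_0/L.
\]
Let $s\le r_0$ and integrate with respect to $dr/r$ over $(0,s/L)$. Since $\int_{\rho/L}^\rho\rho\,r^{-2}dr\le L$, Fubini's theorem gives
\[
\int_0^{s/L}E(r)\,\frac{dr}r\le C_0L\,E(s).
\]
The integral over $(s/L,s)$ is at most $E(s)\log L\le L\,E(s)$. Define $\alpha$ by $1/(2\alpha)=(C_0+1)L$, so that $\alpha=c/\sqrt K$ with $c$ absolute. We have shown that
\[
I(s):=\int_0^sE(r)\,\frac{dr}r\le\frac{E(s)}{2\alpha}=\frac{sI'(s)}{2\alpha}.
\]
Therefore $s^{-2\alpha}I(s)$ is non-decreasing. If $s=re^{1/(2\alpha)}\le r_0$, then
\[
\frac{E(r)}{2\alpha}\le I(s)\le\Bigl(\frac s{r_0}\Bigr)^{2\alpha}I(r_0)\le e\Bigl(\frac r{r_0}\Bigr)^{2\alpha}\frac{E(r_0)}{2\alpha}.
\]
For the remaining $r\le r_0$ the inequality $E(r)\le e(r/r_0)^{2\alpha}E(r_0)$ is trivial. Moreover $E(r_0)\le C\|D^2u\|^2_{L^2(\D_1)}$ by \eqref{null}. With \eqref{pointwise} we arrive at
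\[
\int_{\D(z_0,r)}|D^3u|^2\,dm\le CKr^{2\alpha}\|D^2u\|_{L^2(\D_1)}^2.
\]
Morrey's Dirichlet growth lemma, whose constant is $C/\alpha$, now yields \eqref{mainest}.

The last assertion of the theorem follows from Proposition \ref{example} below, because $\gamma_K<3/\sqrt K$. Corollary \ref{corBel} follows from Proposition \ref{equiv}.
\end{proof}

\section{Homogeneous equations}

We now turn to operators that are positively homogeneous of degree one. Then $\cH(re^{i\vartheta})=rp(\vartheta)$, where $p$ is Lipschitz and
\begin{equation}\label{pbound}
p^2+p'^2\le k^2\qquad\text{a.e.}
\end{equation}
After a hodograph transformation, the growth of solutions will be governed by the ordinary differential equation
\begin{equation}\label{prufer}
\omega'=1+2\sigma\,\frac{1+p\cos\omega-p'\sin\omega}{1-p^2},\qquad\sigma>0.
\end{equation}
By \eqref{pbound}, its solutions satisfy $\omega'\ge1$.

\subsection{An extremal problem}

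The constant $\gamma_K$ comes from the following lemma. Its first step uses the method of Green's theorem from optimal control \cite{Miele}.

\begin{lem}\label{ODE}
Suppose that $p$ satisfies \eqref{pbound} and that a solution of \eqref{prufer} increases from $0$ to $\pi$ on an interval of length $T\ge\pi/3$. Then $\sigma\le1/\gamma_K$.
\end{lem}

\begin{proof}
Write $p=k\sin b$ with $|b|\le\pi/2$. Then \eqref{pbound} says that $b$ is $1$-Lipschitz.

The function $p+\cos\omega$ is positive at the left endpoint and negative at the right one. Its derivative is at most $\sqrt{k^2-p^2}-\sin\omega$. This is negative near any zero, since at a zero $\sin\omega=\sqrt{1-p^2}$. Hence there is exactly one zero $\vartheta_*$. Let $b_*$ and $\omega_*$ be the values of $b$ and $\omega$ there.

\medskip
\noindent\emph{Step 1. The steepest path is the slowest.} Let $\tilde b(\vartheta)$ be the truncation of $b_*+\vartheta-\vartheta_*$ to $[-\pi/2,\pi/2]$, and let $\tilde p=k\sin\tilde b$. Let $\tilde\omega$ solve \eqref{prufer} with $\tilde p$ in place of $p$ and $\tilde\omega(\vartheta_*)=\omega_*$. We claim that the time $\tilde T$ in which $\tilde\omega$ passes from $0$ to $\pi$ satisfies $\tilde T\ge T$.

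Regard the two paths as graphs $p=P(\omega)$ and $p=\tilde P(\omega)$ over $[0,\pi]$, and put
\[
N=1-p^2+2\sigma(1+p\cos\omega)>0.
\]
Along either path,
\[
\frac{db}{d\omega}=\frac{(1-p^2)\,b'}{N-2\sigma k\,b'\cos b\sin\omega}.
\]
The right hand side increases with $b'\in[-1,1]$, and for $b'=1$ it is a smooth function of $(\omega,b)$. The path $\tilde b$ has $\tilde b'=1$ as long as $|\tilde b|<\pi/2$. By comparison, $\tilde P\le P$ on $[0,\omega_*]$ and $\tilde P\ge P$ on $[\omega_*,\pi]$. As seen above, $\tilde P+\cos\omega$ is positive before $\omega_*$ and negative after it. Thus, between the graphs, $p+\cos\omega$ has the sign of $P-\tilde P$.

By \eqref{prufer}, along either path $d\vartheta$ equals the form
\[
\Theta=\frac{(1-p^2)\,d\omega+2\sigma\sin\omega\,dp}{N}.
\]
This form vanishes along the lines $\omega=0$ and $\omega=\pi$, and a computation gives
\[
d\Theta=\frac{4\sigma(1+\sigma)(p+\cos\omega)}{N^2}\,d\omega\wedge dp.
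\]
By Green's theorem,
\[
\tilde T-T=\int_0^\pi\!\!\int_{\tilde P(\omega)}^{P(\omega)}\frac{4\sigma(1+\sigma)(p+\cos\omega)}{N^2}\,dp\,d\omega\ge0.
\]

\medskip
\noindent\emph{Step 2. Estimate for the steepest path.} We may now assume that $b=\tilde b$ and that the interval is $[0,T]$. The symmetry $(\vartheta,\omega,p)\mapsto(T-\vartheta,\pi-\omega,-p)$ allows us to assume that $b_*\ge0$, so that $\omega_*\ge\pi/2$. Put $b_0=b(0)$, $b_1=b(T)$ and $\phi=\omega-b$. Since $p'=k\cos b$ almost everywhere, also where $b$ is truncated, \eqref{prufer} becomes
\[
\phi'=1-b'+2\sigma\,\frac{1-k\sin\phi}{1-k^2\sin^2b}.
\]
Consequently
\begin{equation}\label{separated}
2\sigma\int_0^T\frac{d\vartheta}{1-k^2\sin^2b}=\int_{-b_0}^{\pi-b_1}\frac{d\phi}{1-k\sin\phi}-\int_0^T\frac{(1-b')\,d\vartheta}{1-k\sin\phi}.
\end{equation}
For $s\le\pi/2$ the set $\{|b|<s\}$ has measure at most $2s$. As $T\ge\pi/3$, the integral on the left is at least
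\[
\int_{-\pi/6}^{\pi/6}\frac{db}{1-k^2\sin^2b}=\frac{2}{\sqrt{1-k^2}}\arctan\sqrt{(1-k^2)/3}.
\]

We claim that the right hand side of \eqref{separated} is at most the integral of $(1-k\sin\phi)^{-1}$ over some interval of length $2\pi/3$. This is clear if $b_1-b_0\ge\pi/3$. Otherwise $b$ is truncated somewhere. Since $b_1\ge0$, we must then have $b_1=\pi/2$ and $b_0>\pi/6$. The set where $b'=0$ has measure $T-(b_1-b_0)\ge b_0-\pi/6$. It lies to the right of $\vartheta_*$, so $0\le\phi\le\pi/2$ on it. Hence
\[
\int_0^T\frac{(1-b')\,d\vartheta}{1-k\sin\phi}\ge b_0-\frac\pi6\ge\int_{-b_0}^{-\pi/6}\frac{d\phi}{1-k\sin\phi},
\]
and the claim holds with the interval $[-\pi/6,\pi/2]$.

Among intervals of length $2\pi/3$, the one centred at $\pi/2$ gives the largest integral, namely
\[
\int_{\pi/6}^{5\pi/6}\frac{d\phi}{1-k\sin\phi}=\frac4{\sqrt{1-k^2}}\arctan\sqrt{K/3}.
\]
Comparing with \eqref{gamma}, we conclude that $\sigma\le1/\gamma_K$.
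\end{proof}

\subsection{The hodograph transformation}

\begin{prop}\label{cone}
Let $F$ be positively homogeneous of degree one and satisfy \eqref{ell}. Let $u$ be a solution that is not a quadratic polynomial.
\begin{enumerate}
\item If $u$ is defined in a disc about the origin and $D^2u(0)=0$, then there is $\alpha\ge\gamma_K$ such that $|D^3u(z)|\simeq|z|^{\alpha-1}$ for a.e. $z$ near $0$.
\item If $u$ is entire and $|D^2u(z)|\le C|z|^\beta$ for $|z|\ge1$, then $\beta\ge\gamma_K$.
\end{enumerate}
\end{prop}

\begin{proof}
Every non-zero matrix with $F(M)=0$ has the form
\[
M=e^tn(\varthe),\qquad n(\vartheta)=\bigl(1-p(\vartheta)^2\bigr)^{-1/2}\,\bM\bigl(e^{i\vartheta},p(\vartheta)\bigr).
\]
The coordinates $(t,\vartheta)$ are related to $\log w$ by a bi-Lipschitz map.

The map $w$ is quasiregular and non-constant. By the Sto\"ilow factorization \cite[Chapter 5]{AIM}, it is the composition of a holomorphic function with a $K$-quasiconformal map $\Phi$. In case (2) we take $\Phi$ to be a homeomorphism of $\C$. Then $|z|\le C|\Phi(z)|^K$ for large $z$, so the holomorphic factor is a polynomial. In both cases, therefore, $w$ is a covering of some finite degree $d\ge1$ between punctured neighbourhoods of $0$, respectively of $\infty$.

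We may thus regard $z$ as a locally quasiconformal function of $(t,\vartheta)$. Here $\vartheta\in\R/2\pi d\Z$, and $t<t_0$ in case (1) while $t>t_0$ in case (2). Each curve $z(t,\cdot)$ winds once around the origin. In case (1) we have $z\to0$ as $t\to-\infty$. In case (2) we have $z\to\infty$ as $t\to\infty$, at most exponentially fast.

The symmetry of $D^3u$ means that $(\partial_aM)b=(\partial_bM)a$ for $M=D^2u$ and all vectors $a,b$. Taking $a=z_t$ and $b=z_\vartheta$, we get $nz_\vartheta=n'z_t$ almost everywhere. Using $\bM(w,h)\xi=h\xi+\bar w\bar\xi$ one finds $n^{-1}n'=iW$, so that
\begin{equation}\label{canonical}
z_\vartheta=iWz_t,\qquad\text{where}\quad W\xi=\frac{\xi+(p-ip')e^{-i\vartheta}\bar\xi}{1-p^2}.
\end{equation}
By \eqref{pbound}, the real-linear map $W=W(\vartheta)$ is symmetric, bounded and uniformly positive definite.

Hence \eqref{canonical} reads $z_t=\cD z$, where $\cD=-W^{-1}i\partial_\vartheta$ is self-adjoint for the real inner product $\int\langle W\xi,\eta\rangle\,d\vartheta$. Its domain is $W^{1,2}(\R/2\pi d\Z)$, with an equivalent graph norm, and its resolvent is compact. Expanding in an orthonormal basis of eigenfunctions gives
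\[
z(t,\cdot)=\sum_jc_je^{\sigma_jt}\xi_j,
\]
where the real eigenvalues $\sigma_j$ have no finite accumulation point.

In case (1) only positive $\sigma_j$ occur, and we let $\sigma$ be the smallest of those that do. In case (2) those that occur are bounded above, and we let $\sigma$ be the largest. It is positive. As $t\to-\infty$, respectively $t\to\infty$, dominated convergence gives
\[
e^{-\sigma t}z\to\xi\quad\text{and}\quad e^{-\sigma t}z_t\to\sigma\xi
\]
in the graph norm, and hence uniformly. Here $\xi$ is a non-trivial solution of $\xi'=i\sigma W\xi$. It vanishes nowhere, so it too winds once around the origin.

It follows that $|z|\simeq|z_t|\simeq|z_\vartheta|\simeq e^{\sigma t}$, and that the Jacobian $\langle z_t,Wz_t\rangle$ is comparable to $e^{2\sigma t}$. Since $D^2u$ and its gradient in $(t,\vartheta)$ have size comparable to $e^t$, we obtain
\[
|D^2u|\simeq|z|^{1/\sigma}\quad\text{and}\quad|D^3u|\simeq|z|^{1/\sigma-1}
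\]
near $0$, respectively near $\infty$.

It remains to show that $\sigma\le1/\gamma_K$. We have $(\arg\xi)'=\sigma\langle W\xi,\xi\rangle/|\xi|^2$, so $\omega=\vartheta+2\arg\xi$ solves \eqref{prufer}. Over a period of length $2\pi d$ it increases by $2\pi(d+2)$. The points where $\omega\in\pi\Z$ therefore divide the circle into $2(d+2)$ intervals, one of which has length at least
\[
\frac{\pi d}{d+2}\ge\frac\pi3.
\]
Equation \eqref{prufer} is invariant under $(\omega,p)\mapsto(\omega-\pi,-p)$. So Lemma \ref{ODE} applies to this interval and completes the proof.
\end{proof}

\subsection{Isaacs equations}

For $j=-1,0,1$ let $\nu_j=e^{ij\pi/3}$ and
\[
L_j=K\partial_{\nu_j}^2+\partial_{i\nu_j}^2.
\]
The median of three numbers is the largest of their pairwise minima. Hence
\begin{equation}\label{median}
\med\{L_{-1}u,L_0u,L_1u\}=0
\end{equation}
is an Isaacs equation of the form \eqref{Isaacs}.

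\begin{prop}\label{example}
Equation \eqref{median} has a non-zero solution $u\in C^2(\C)$ that is homogeneous of degree $2+\gamma_K$.
\end{prop}

\begin{proof}
Write $\gamma=\gamma_K$. In the sector $|\theta|\le\pi/6$, where $\theta=\arg z$, set
\[
u=\Im\zeta^{2+\gamma},\qquad\zeta=x+i\sqrt K\,y.
\]
On the ray $\theta=\pi/6$ we have $\arg\zeta=\arctan\sqrt{K/3}$ and $\arg\zeta_\theta=\pi-\arctan\sqrt{3K}$. By \eqref{gamma}, the product $\zeta^{1+\gamma}\zeta_\theta$ is real there, that is, $u_\theta=0$. Extend $u$ to the plane by $u(e^{i\pi/3}z)=-u(z)$. Since $u$ is odd in $\theta$, this is the even reflection across the ray. Thus $u\in C^2(\C)$.

Equation \eqref{median} is invariant under the rotation by $\pi/3$ and under $u\mapsto-u$, so it suffices to check it in the first sector. There, with $a=(2+\gamma)(1+\gamma)$,
\[
u_{xx}=a\Im\zeta^\gamma,\qquad u_{xy}=a\sqrt K\Re\zeta^\gamma,\qquad u_{yy}=-Ku_{xx}.
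\]
Hence $L_0u=0$ and
\[
L_{\pm1}u=\tfrac{\sqrt3}2(K-1)\Bigl(\pm u_{xy}-\tfrac{\sqrt3}2(K+1)u_{xx}\Bigr).
\]
By \eqref{gamma},
\[
|\tan(\gamma\arg\zeta)|\le\sqrt{(1-k^2)/3}=\frac{2\sqrt K}{\sqrt3\,(K+1)}.
\]
Therefore $L_{-1}u\le0\le L_1u$, and the median vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Since $w$ is quasiregular and non-constant, $u$ is not quadratic on any disc. Translate $z_0$ to the origin and subtract the second order Taylor polynomial of $u$. The new operator $M\mapsto F(D^2u(z_0)+M)$ is piecewise affine and vanishes at $0$. Near $M=0$ it therefore agrees with a positively homogeneous operator satisfying \eqref{ell}. As $D^2u$ is continuous, Proposition \ref{cone}(1) applies in a small disc and gives the behaviour of $D^3u$.

In particular $|D^3u|\le C|z-z_0|^{\gamma_K-1}$ near each point $z_0$. This gives the $W^{3,q}$-regularity, and it shows that $D^3u$ is locally bounded in a punctured neighbourhood of $z_0$. It also gives $\int_B|D^3u|^2\,dm\le Cr^{2\gamma_K}$ for all discs $B$ of radius $r$ near $z_0$. Thus $u\in C^{2,\gamma_K}_{\loc}$ by Morrey's lemma.

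The Hessian of the solution in Proposition \ref{example} is non-zero and homogeneous of degree $\gamma_K$. Near the origin it is therefore neither in $C^\beta$ for $\beta>\gamma_K$ nor in $W^{1,q}$ for $q=2/(1-\gamma_K)$.
\end{proof}

\section{Schauder estimates}

We deduce Theorem \ref{DC} from the Liouville theorem in Proposition \ref{cone}(2) by a scaling argument of the type used in \cite{Simon}. Two rescalings are needed, because the first limit operator need not be homogeneous.

\begin{proof}[Proof of Theorem \ref{DC}]
We may assume that the solutions are $C^2$ in the closed disc. If the estimate fails, there are operators $F_j$ as in the theorem, solutions $u_j$ and radii $\rho_j$ such that
\[
m_j(1)=1\quad\text{and}\quad\rho_j^{-\beta}m_j(\rho_j)>j,\qquad\text{where } m_j(r)=\osc_{\D_r}D^2u_j.
\]
Let $r_j$ maximize $r^{-\beta}m_j(r)$ on $[\rho_j,1]$. Then $r_j\to0$. With $\tau_j=m_j(r_j)$ and $q_j$ the second order Taylor polynomial of $u_j$ at $0$, put
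\[
U_j(z)=\frac{(u_j-q_j)(r_jz)}{\tau_jr_j^2},\qquad G_j(M)=\frac{F_j(D^2q_j+\tau_jM)}{\tau_j}.
\]
Then $G_j(D^2U_j)=0$. The oscillation of $D^2U_j$ over $\D_R$ equals $1$ for $R=1$ and is at most $R^\beta$ for $1\le R\le1/r_j$. Each $G_j$ satisfies \eqref{ell} and is the difference of two convex $\Lambda$-Lipschitz functions vanishing at $0$.

By Theorem \ref{main} and the Arzel\`a--Ascoli theorem, a subsequence of $U_j$ converges in $C^2_{\loc}$ to an entire solution $U$ of $G(D^2U)=0$, where $G$ is an operator of the same kind. The function $U$ vanishes to second order at the origin, and $m(R)=\osc_{\D_R}D^2U$ satisfies
\[
m(1)=1,\qquad m(R)\le R^\beta\quad\text{for }R\ge1.
\]
Rescaling \eqref{mainest} gives $m(1)\le C(K)R^{-c/\sqrt K}m(R)$. Hence $m(R)\to\infty$.

Now fix $\beta<\beta'<\gamma_K$, and let $R_j$ maximize $R^{-\beta'}m(R)$ on $[j,\infty)$. The functions
\[
V_j(z)=\frac{U(R_jz)}{m(R_j)R_j^2}
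\]
solve the equations with operators $G(m(R_j)M)/m(R_j)$. The oscillation of $D^2V_j$ over $\D_R$ equals $1$ for $R=1$ and is at most $R^{\beta'}$ for $R\ge1$. If $g$ is convex and Lipschitz, then $g(\tau M)/\tau$ converges locally uniformly to a positively homogeneous function as $\tau\to\infty$. So our operators converge to a positively homogeneous operator satisfying \eqref{ell}. A subsequence of $V_j$ converges in $C^2_{\loc}$ to an entire solution $V$ of the limit equation. This solution is not quadratic, and $|D^2V(z)|\le|z|^{\beta'}$ for $|z|\ge1$. This contradicts Proposition \ref{cone}(2).
\end{proof}

\begin{rem}\label{directional}
Let $F$ be any operator satisfying \eqref{ell} that has one-sided directional derivatives at the matrix $D^2u(z_0)$. Then
\[
\osc_{\D(z_0,r)}D^2u=O(r^\beta)\qquad\text{for every }\beta<\gamma_K.
\]
Indeed, otherwise we can run the first rescaling above with $u$ and $z_0$ fixed. Then $\tau_j\to0$, so the limit $G$ is the directional derivative of $F$. It is positively homogeneous, and Proposition \ref{cone}(2) gives a contradiction. A pointwise exponent below $\gamma_K$ can therefore occur only at a Hessian where $F$ fails to be directionally differentiable.
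\end{rem}

\begin{proof}[Proof of Corollary \ref{Schauder}]
We use Caffarelli's perturbation theorem \cite[Theorem 8.1]{CC}. It gives $C^{2,\beta}_{\loc}$-regularity under \eqref{Holderdata}, provided that for some $\bar\alpha>\beta$ the solutions of the frozen equations
\[
F(D^2v+M,z_0)=0,\qquad\text{where }F(M,z_0)=0,
\]
satisfy $\|v\|_{C^{2,\bar\alpha}(\D_{1/2})}\le C\|v\|_{L^\infty(\D_1)}$ uniformly in $M$ and $z_0$. Nirenberg's estimate bounds $\|v\|_{C^2(\D_{3/4})}$ by $C(K)\|v\|_{L^\infty(\D_1)}$. Theorem \ref{main} then gives the hypothesis with $\bar\alpha=c/\sqrt K$.

For the operator \eqref{Isaacs}, the functions $\mu_i(M)=\max_j\bigl(g_{ij}-\tr(A_{ij}M)\bigr)$ are convex, and
\[
F=\max_i\sum_{l\ne i}\mu_l-\sum_l\mu_l.
\]
So the frozen operators are differences of convex functions whose Lipschitz constants depend only on $m$ and $K$. Theorem \ref{DC} gives the hypothesis for every $\bar\alpha<\gamma_K$.
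\end{proof}

\end{document}
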